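\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title[Mixing of torus flows with rest points]{Rest points, degenerating lattices and mixing of flows on tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kochergin proved in 1975 that special flows over irrational circle rotations are mixing when the roof has power singularities. We solve the corresponding problem for flows on tori of every dimension $n\geq3$. If $f\geq0$ is smooth and has zeros, all of them non-degenerate, then the flow of the vector field $f\omega$ is mixing for every non-resonant $\omega\in\R^n$. For zeros with arbitrary definite homogeneous leading terms of degree less than $n$, it is mixing for almost every $\omega$. In that generality Kochergin's theorem fails: there is a real analytic $f$ on $\T^7$, with a single quartic zero, whose flow is rigid for a residual set of $\omega$. In the proofs, continued fractions are replaced by limits of lattices under diagonal rescaling.
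\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our aim is to determine when a linear flow on a torus of dimension $n\geq3$ becomes mixing after it is slowed down so as to stop at finitely many points. For $n=2$ one obtains a special flow over a circle rotation whose roof has power singularities. Kochergin \cite{Ko} showed that such a flow is mixing for every irrational rotation number. We prove that this remains true in all dimensions if the rest points are non-degenerate. For degenerate rest points it is true for almost every frequency vector, but in general not for all.

Two tools are lost in higher dimension. One is the continued fraction expansion, which describes how a piece of orbit is arranged. The other is the convexity of $|x|^{-\gamma}$, which prevents different passages near a rest point from cancelling each other. For a non-degenerate rest point on $\T^4$ the singular part of the roof is a Newtonian potential, and its derivatives do cancel when the orbit accumulates on a family of planes.

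Let us fix the setting. A vector $\omega\in\R^n$ is \emph{non-resonant} if its coordinates are linearly independent over $\mathbb Q$. Let $f\colon\T^n\to[0,\infty)$ be continuous, with a finite non-empty set of zeros $o_1,\dots,o_J$, and smooth elsewhere. Put $\rho=1/f$. We say that $o_j$ has \emph{order} $a\in(1,n)$ and \emph{profile} $\rho_j$ if $\rho_j$ is positive and real analytic on $\R^n-\{0\}$, is positively homogeneous of degree $-a$, and for some $\kappa>0$
\begin{equation}\label{order}
\nabla^m\big(\rho(o_j+w)-\rho_j(w)\big)=O(|w|^{\kappa-a-m})\qquad(w\to0,\ m\geq0).
\end{equation}
If every zero has an order, then $f$ is $C^1$ and $\rho$ is integrable. The flow $T^t$ of
\begin{equation}\label{ode}
\dot x=f(x)\,\omega
\end{equation}
preserves the probability measure $\mu$ proportional to $\rho\,dx$, and mixing always refers to $\mu$. A non-degenerate zero of a smooth $f\geq0$ has order $2$ and profile $1/Q_j$, where $Q_j$ is a positive definite quadratic form.

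\begin{theorem}\label{thmA}
Let $n\geq3$, and let $f\geq0$ be a smooth function on $\T^n$ with at least one zero, all of whose zeros are non-degenerate. Then the flow \eqref{ode} is mixing for every non-resonant $\omega$.

More generally, the conclusion holds whenever all zeros have the same order $a\in(1,n)$ and the Fourier transforms $\widehat\rho_j$ of their profiles are positive on $\R^n-\{0\}$.
\end{theorem}

The second statement contains the first, because $Q^{-a/2}$ has a positive Fourier transform for every positive definite $Q$. As an example, the flow of
\[
\dot x=(\sin^2\pi x_1+\dots+\sin^2\pi x_n)\,\omega
\]
is mixing for all $n\geq3$ and all non-resonant $\omega$.

\begin{theorem}\label{thmB}
Let $n\geq3$, and suppose that each zero of $f$ has an order in $(1,n)$. The orders may differ and the profiles are arbitrary. Then the flow \eqref{ode} is mixing for Lebesgue almost every $\omega$.
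\end{theorem}

A flow is \emph{rigid} if $T^t$ converges to the identity in measure along a sequence $t\to\infty$. A rigid flow is not mixing, so our last result shows that the Fourier condition in Theorem \ref{thmA} cannot be dropped.

\begin{theorem}\label{thmC}
There is a real analytic $f\geq0$ on $\T^7$ with exactly one zero, of order $4$, such that the flow \eqref{ode} is mixing for almost every $\omega$ and rigid for a residual set of $\omega$.
\end{theorem}

\begin{proof}[Outline of the proof of Theorem \ref{thmA}]
The flow is a special flow over a translation $x\mapsto x+\alpha$ of $\T^d$, $d=n-1$. Mixing follows if, near most points, the Birkhoff sums of the roof are well approximated by polynomials of bounded degree and large oscillation. An orbit of length $N$, seen at a spatial scale $r$, is described by the lattice
\[
\{(rk,\,N(k\cdot\alpha+l)):k\in\Z^d,\ l\in\Z\}.
\]
We choose $r$ so that this lattice has a vector of length about one and none much shorter. The lattices then subconverge to a discrete group, possibly of lower rank. For every $\alpha$, at most two choices of $r$ account for almost all points.

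At these scales the high derivatives of the Birkhoff sum converge to those of the potential of a positive measure, which is carried by pieces of parallel affine subspaces. If its support does not disconnect $\R^d$, ellipticity shows that the potential is nowhere a polynomial. Otherwise the support is layered and we average along the layers. This gives the same conclusion unless $n-a$ is an even integer. In that case the potential can be a polynomial between the layers, and we show that its leading coefficient does not vanish.
\end{proof}

Flows of the form \eqref{ode} go back to Stepanoff \cite{St} and Oxtoby \cite{Ox}. If $f$ is smooth and has no zeros, then for Diophantine $\omega$ the flow is conjugate to a linear one, by the argument of Kolmogorov \cite{Kol}. Over circle rotations, Kochergin's theorem was followed by mixing for asymmetric logarithmic singularities \cite{SK}. For classes of power singularities it was refined to polynomial decay of correlations \cite{F1}, Lebesgue spectrum \cite{FFK} and mixing of all orders \cite{KR}. Over higher-dimensional translations, Fayad \cite{F2} constructed mixing analytic time changes without zeros, and Fr\c aczek and Lema\'nczyk \cite{FL} obtained mixing for certain piecewise smooth roofs. Both results concern specially chosen frequency vectors. We refer to \cite{DF2} for a survey. To our knowledge, mixing of the flows in Theorem \ref{thmA} was not previously known even for almost every $\omega$.

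Our mixing criterion is a version, with polynomials in place of linear functions, of the uniform stretching used in \cite{Ko,SK,F2}. The use of diagonal flows on lattices in place of continued fractions is due to Dani \cite{Da} and Lagarias \cite{La}, and was applied to flows on tori by Khanin, Lopes Dias and Marklof \cite{KLM}. Rescaled orbits and Birkhoff sums of random translations are described by lattices in \cite{Ma,DF1}. Here $\alpha$ is fixed and arbitrary, so the degenerate limits have to be analysed as well.

Our arguments use compactness and give no rate of mixing. They also leave open the spectral type of these flows, and the case of analytic $f$ with arbitrary zero set.

Section \ref{sec:special} contains the mixing criterion and Section \ref{sec:lattices} the analysis of the lattices. Theorem \ref{thmA} is proved in Section \ref{sec:all}, with one estimate deferred to the appendix. Theorems \ref{thmB} and \ref{thmC} are proved in Section \ref{sec:deg}.

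\section{Special flows and stretching}\label{sec:special}

\subsection{The roof function}

We write $e(t)=\exp(2\pi\ii t)$, and $\|t\|$ for the distance from $t$ to $\Z$. The notation $A\ll B$ means $|A|\leq CB$ for a constant $C$. Put $d=n-1\geq2$. After constant rescalings and a translation we may assume that $\omega=(\alpha,1)$, that $\int\rho=1$, and that $o_j=(o_j',h_j)$ with $0<h_j<1$. Then $T^t$ is isomorphic to the special flow over $x\mapsto x+\alpha$ on $\T^d$ under the roof
\[
\vf(x)=\int_0^1\rho(x+h\alpha,h)\,dh,\qquad \int\vf=1,\quad\inf\vf>0 .
\]
The roof is smooth outside the set $Z$ of the points $z_j=o_j'-h_j\alpha$, which need not be distinct. Put $\delta(x)=\min\{1,\dist(x,Z)\}$.

Let $a$ be the largest order of a zero, and set
\[
\gamma=a-1>0,\qquad \beta=d-\gamma=n-a>0 .
\]
If $o_j$ has order $a$, put $\vf_j(u)=\int_\R\rho_j(u+h\alpha,h)\,dh$. This function is positive and analytic on $\R^d-\{0\}$, and homogeneous of degree $-\gamma$. Its Fourier transform $\widehat\vf_j(\xi)=\widehat\rho_j(\xi,-\xi\cdot\alpha)$ is smooth away from $0$ and homogeneous of degree $-\beta$. If $o_j$ has smaller order, put $\vf_j=0$.

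Consider the periodization $\Phi_j(x)=\sum_{k\neq0}\widehat\vf_j(k)e(k\cdot x)$. If $\chi$ is a cutoff equal to $1$ near $0$, the Fourier transform of $(1-\chi)\vf_j$ decays rapidly at infinity. Poisson summation therefore shows that $\Phi_j$ is smooth away from $0$, that $\Phi_j-\vf_j$ is smooth near $0$, and that for $x\neq0$
\begin{equation}\label{period}
\nabla^m\Phi_j(x)=\sum_{p\in\Z^d}\nabla^m\vf_j(x+p)\qquad(m>\beta).
\end{equation}
Integrating \eqref{order} and decreasing $\kappa$, we get
\begin{equation}\label{decomp}
\vf=\sum_j\Phi_j(\cdot-z_j)+\psi,\qquad \nabla^m\psi\ll\delta^{\kappa-\gamma-m}\quad(m\geq0).
\end{equation}
We take $\kappa$ so small that $\gamma+m-\kappa>d$ for every integer $m>\beta$.

\subsection{A criterion for mixing}

In this subsection we use only that $Z$ is closed and null, that $\int\vf=1$ and $\inf\vf>0$, and that $\nabla^m\vf\ll\delta^{-\gamma-m}$ for all $m$.

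Write $S_s\vf(x)=\sum_{0\leq i<s}\vf(x+i\alpha)$. By the ergodic theorem there are integers $E_N\to\infty$ with
\begin{equation}\label{window}
E_N=o(N),\qquad \max_{s\leq2N}\int|S_s\vf-s|\,dx=o(E_N).
\end{equation}
Fix such a sequence, and let $I_N$ be the set of integers $s$ with $|s-N|\leq E_N$. Define
\[
D_m(x,s)=\sum_{0\leq i<s}\delta(x+i\alpha)^{-\gamma-m},\qquad
\Lambda_K(x,s)=\max_{1\leq m\leq K}|\nabla^mS_s\vf(x)|^{1/m},
\]
and
\[
\Theta_K(x,N)=\max_{s\in I_N}\frac{D_{K+1}(x,s)^{1/(K+1)}}{\Lambda_K(x,s)} .
\]

\begin{proposition}\label{criterion}
Suppose that for every sequence of integers $N\to\infty$ and every $\eps>0$ there are a subsequence and an integer $K$ such that
\[
\limsup\Leb\{x:\Theta_K(x,N)>\eta\}\leq\eps\qquad\text{for all }\eta>0 .
\]
Then the special flow is mixing.
\end{proposition}

\begin{proof}
Let $g_1,g_2$ be continuous with compact support in $\{(x,h):x\notin Z,\ 0<h<\vf(x)\}$, and put $g=g_2-\int g_2\,d\mu$. Assume that $|g_1|,|g|\leq1$ and that $g_1$ is supported in $h\leq h_0$. It suffices to show that $\int g_1\cdot g\circ T^t\,d\mu\to0$. Take a sequence $t\to\infty$ and $\eps>0$, put $N=\lfloor t\rfloor$, and choose the subsequence and $K$ from the hypothesis.

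Let $\mathcal Q$ be the compact set of real polynomials of degree at most $K$ which have a zero in $[0,1]^d$ and supremum norm $1$ there. None of them is constant. Hence the image of Lebesgue measure under $Q\in\mathcal Q$ has a density. This density depends continuously on $Q$ in $L^1(\R)$, as one sees by removing a small neighbourhood of the critical set of $Q$. The densities thus form a compact subset of $L^1(\R)$, and Birkhoff's theorem gives, for almost every point $q$,
\[
\lim_{A\to\infty}\ \sup_{Q\in\mathcal Q}\Big|\int_{[0,1]^d}g(T^{-AQ(v)}q)\,dv\Big|=0 .
\]
Choose $A_0$ and a set $Y$ with $\mu(Y)>1-\eps$ such that the supremum is at most $\eps$ for $q\in Y$ and $A\geq A_0$.

Let $R\geq1$ be large and then $\eta>0$ small, as specified below. Write $T^t(x,h)=(x+s\alpha,h')$, so that $h'=t+h-S_s\vf(x)$. Call $(x,h)$ \emph{good} if
\[
h\leq h_0,\qquad s\in I_N,\qquad \Theta_K(x,N)\leq\eta,\qquad q:=T^t(x,h)\in Y .
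\]
By \eqref{window}, the second condition fails on a subset of $\{h\leq h_0\}$ of measure $o(1)$.

For a good point, put $\Lambda=\Lambda_K(x,s)$ and let $\mathcal C$ be the dyadic cube containing $x$ with side in $(R/\Lambda,2R/\Lambda]$. Let $P$ be the Taylor polynomial of degree $K$ of $S_s\vf-S_s\vf(x)$ at $x$. By the equivalence of norms on polynomials,
\[
cR\leq\sup_{\mathcal C}|P|\leq CR^K,
\]
where $c,C$ depend only on $K$ and $d$. Fix $R$ with $cR\geq A_0$. Since $\Theta_K\leq\eta$, we have $1/\Lambda\leq\eta\min_{i<s}\delta(x+i\alpha)$. For small $\eta$ it follows that $\mathcal C$ has diameter $O(R\eta)$ and that $D_{K+1}(\cdot,s)\ll D_{K+1}(x,s)$ on $\mathcal C$. The Taylor remainder on $\mathcal C$ is then $O((R\eta)^{K+1})$.

The function $G(x,\sigma)=g(T^\sigma(x,0))$ is continuous on the set of $(x,\sigma)$ for which the orbit of $x$ avoids $Z$. For almost every $x'\in\mathcal C$,
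\[
G(x',t+h)=G\big(x'+s\alpha,\ h'-P(x')+O((R\eta)^{K+1})\big).
\]
By Egorov's theorem we may remove a further set of measure $\eps$ from $Y$, and choose $\eta$ independently of $t$, so that the right side is within $\eps$ of $g(T^{-P(x')}q)$. The mean of $G(\cdot,t+h)$ over $\mathcal C$ is then at most $2\eps$ in absolute value. We may also assume that $g_1(\cdot,h)$, extended by zero, oscillates by at most $\eps$ on $\mathcal C$.

For fixed $h$, the maximal cubes obtained in this way are disjoint and cover the good points. Summing over them and integrating in $h$, we find
\[
\limsup\Big|\int g_1\cdot g\circ T^t\,d\mu\Big|\leq 3\eps h_0+\eps h_0+2\eps .
\]
The sequence and $\eps$ were arbitrary, so the flow is mixing.
\end{proof}

\begin{remark}
The criterion is easy to verify when a substitute for convexity is available. Suppose that $\Delta\vf\geq c\,\delta^{-\gamma-2}-C$ and that $\delta^{-\gamma-2}$ is not integrable. Then $D_2/s\to\infty$ almost everywhere, so that $\Lambda_2^2\gg D_2$ for large $s$. Since $D_3\leq D_2^{(\gamma+3)/(\gamma+2)}$, we get $\Theta_2\to0$. In particular, a roof equal to $\delta^{-\gamma}$, $0<\gamma<1$, near a smooth closed hypersurface $Z$ gives a mixing flow over every minimal translation. The roofs in Theorem \ref{thmA} satisfy no such inequality in general.
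\end{remark}

\section{Rescaled orbits and limits of lattices}\label{sec:lattices}

\subsection{The lattices}

For $N,r>0$ put
\[
L_N(r)=\{(rk,\,N(k\cdot\alpha+l)):k\in\Z^d,\ l\in\Z\}\subset\R^d\times\R .
\]
This lattice has covolume $Nr^d$. Its dual is the rescaled orbit
\[
L_N(r)^*=\{((p-i\alpha)/r,\ i/N):p\in\Z^d,\ i\in\Z\}.
\]
Vectors in $\R^d\times\{0\}$ will be called \emph{horizontal}, and non-zero vectors in $\{0\}\times\R$ \emph{vertical}.

\begin{lemma}\label{count}
If $L_N(r)$ has $n_0$ points in the open ball of radius $c$ about $0$, then every unit ball contains at most $C(c)\,n_0Nr^d$ points of $L_N(r)^*$.
\end{lemma}

\begin{proof}
Apply Poisson summation to the translates of a non-negative Schwartz function which is at least $1$ on the unit ball and whose Fourier transform is supported in the open ball of radius $c$.
\end{proof}

Fix a sequence $N\to\infty$. The quantities $r,x,s,k$ below depend on $N$, and we pass to subsequences without changing notation. A sequence $r\to0$ is a \emph{scale} if the non-zero vectors of $L_N(r)$ stay bounded away from $0$. Minkowski's theorem then gives $Nr^d\gg1$, so that
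\begin{equation}\label{amp}
A:=Nr^\beta\gg r^{-\gamma}\to\infty .
\end{equation}

Along a subsequence, $L_N(r)$ converges on compact sets to a discrete group $\Gamma$. Choose lattice vectors converging to a basis of $\Gamma$, and extend this choice linearly. Each $g\in\Gamma$ is then the limit of vectors $(rk_g,N(k_g\cdot\alpha+l_g))$. By uniform discreteness, every convergent sequence of lattice vectors is eventually of this form.

\subsection{Choice of scales}

Let $H=\{v:g\cdot v\in\Z\text{ for all }g\in\Gamma\}$. Let $V$ be its identity component, a subspace of dimension $d+1-\operatorname{rank}\Gamma$, and let $V'$ be the projection of $V$ to $\R^d$.

\begin{lemma}\label{scales}
Every sequence $N\to\infty$ has a subsequence with a scale $r$ such that $V'\neq\R^d$ and one of the following holds.
\begin{itemize}
\item[(I)] $\Gamma$ contains no vertical vector.
\item[(II)] The vertical vectors of $\Gamma$ are the non-zero multiples of some $g_*=(0,\theta_*)$. With $k_*=k_{g_*}$, the sequence $r_*=1/|k_*|$ is also a scale. Its limit group is generated by $(\xi_*,\theta_*)$, where $\xi_*=\lim k_*/|k_*|$.
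\end{itemize}
\end{lemma}

\begin{proof}
Let $1/r$ be the least length of a vector $k\neq0$ with $N\|k\cdot\alpha\|\leq1$. Since $\omega$ is non-resonant, $r\to0$. By minimality $r$ is a scale, and $\Gamma$ contains a vector $(\xi,\theta)$ with $|\xi|=1$. If $\Gamma$ has rank at least two, or is generated by a horizontal vector, then $V'\neq\R^d$.

Otherwise $\Gamma$ is generated by some $g=(\xi,\theta)$ with $\theta\neq0$. Let $1/r'$ be the least value of $|k|$ over the pairs $(k,l)\notin\Z(k_g,l_g)$ with $N|k\cdot\alpha+l|\leq|\theta|/2$. Then $r'/r\to0$, because $\Gamma=\Z g$. By minimality $r'$ is a scale. Its limit group contains $(0,\theta)$ and a vector whose horizontal part has length one, so it has rank at least two. We replace $r$ by $r'$.

Suppose finally that $\Gamma$ contains vertical vectors, with generator $g_*$. Then $r/r_*\to0$, and $r_*\to0$ by non-resonance. A bounded sequence in $L_N(r_*)$ gives a bounded sequence in $L_N(r)$ whose limit points lie in $\Z g_*$. It therefore comes, for large $N$, from multiples of $(k_{g_*},l_{g_*})$. This proves (II).
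\end{proof}

\subsection{Convergence of Birkhoff sums}

Let $r$ be any scale, with limit group $\Gamma$. Define a map $\pi=\pi_N$ from $\T^d$ to the torus $\widehat\Gamma$ of characters of $\Gamma$ by $\pi(x)(g)=e(k_g\cdot x)$. For $g\neq0$ we have $k_g\neq0$ eventually. Hence the image of Lebesgue measure under $\pi$ converges weakly to Haar measure. We may assume that $\pi(z_j)\to\zeta_j$ for each $j$.

For $y\in\widehat\Gamma$, the set
\[
H_j(y)=\{v\in\R^{d+1}:y(g)e(g\cdot v)=\zeta_j(g)\text{ for all }g\in\Gamma\}
\]
is a coset of $H$. We equip it with the Haar measure of mean density one, whose Fourier series is $\sum_gy(g)\overline{\zeta_j(g)}e(g\cdot v)$. Restrict this measure to $\R^d\times[0,1]$ and let $\nu_j^y$ be its projection to $\R^d$. Let $\Sigma^y$ be the projection of $\bigcup_jH_j(y)\cap(\R^d\times[0,1])$, which is a closed set.

We call $y$ \emph{regular} if $0\notin\Sigma^y$ and the hyperplanes $\R^d\times\{0\}$ and $\R^d\times\{1\}$ carry no mass. In that case $\Sigma^y$ is the support of $\sum_j\nu_j^y$. For $m>\beta$ put
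\begin{equation}\label{field}
W_m(u)=\sum_j\int\nabla^m\vf_j(u-w)\,d\nu_j^y(w),\qquad u\notin\Sigma^y .
\end{equation}
These functions are analytic, and $\nabla W_m=W_{m+1}$.

Their finite counterparts involve the measures
\begin{equation}\label{atoms}
\nu_j^{x,s}=\frac1{Nr^d}\sum_{0\leq i<s}\ \sum_{p\in\Z^d}\operatorname{Dirac}\Big(\frac{z_j+p-x-i\alpha}r\Big).
\end{equation}
By Lemma \ref{count}, these give uniformly bounded mass to unit balls when $s\leq2N$.

\begin{proposition}\label{converge}
Suppose that $\pi(x)\to y$ with $y$ regular, and that $s/N\to1$. Then $\nu_j^{x,s}\to\nu_j^y$ vaguely. For $m>\beta$ we have $D_m(x,s)\ll Ar^{-m}$, and
\[
A^{-1}r^m\nabla^mS_s\vf(x+ru)\to W_m(u)
\]
uniformly on compact subsets of $\R^d-\Sigma^y$.
\end{proposition}

\begin{proof}
Consider counting measure on $((z_j-x)/r,0)+L_N(r)^*$, divided by $Nr^d$. By Poisson summation it equals $\sum e(k\cdot(x-z_j))e(g\cdot v)$, summed over $g=(rk,\theta)\in L_N(r)$. When tested against a Schwartz function with compactly supported Fourier transform, it converges to the Haar measure of $H_j(y)$. By Lemma \ref{count} it converges vaguely. Restricting to $\R^d\times[0,s/N)$ and projecting gives the first claim. Pairing with the vectors of $\Gamma$ shows that all limit points of the translated lattice lie in $H_j(y)$. So a compact set disjoint from $\Sigma^y$ eventually stays at positive distance from all atoms in \eqref{atoms}.

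By \eqref{period}, \eqref{decomp} and homogeneity,
\begin{multline}\label{approx}
A^{-1}r^m\nabla^mS_s\vf(x+ru)\\
=\sum_j\int\Big(\nabla^m\vf_j(u-w)+O\big(r^\kappa|u-w|^{\kappa-\gamma-m}\big)\Big)\,d\nu_j^{x,s}(w).
\end{multline}
Since $\gamma+m-\kappa>d$, the tails are uniformly small and we can pass to the limit. In the same way, $A^{-1}r^mD_m\ll\sum_j\int|w|^{-\gamma-m}d\nu_j^{x,s}\ll1$.
\end{proof}

We shall use this as follows. If, in the situation of the proposition,
\begin{equation}\label{goal}
|\nabla^mS_s\vf(x)|\gg Ar^{-m}\qquad\text{for some integer }m\geq\beta,
\end{equation}
then by \eqref{amp}, for all $K\geq m$,
\begin{equation}\label{gain}
\frac{D_{K+1}(x,s)^{1/(K+1)}}{\Lambda_K(x,s)}\ll A^{\frac1{K+1}-\frac1m}\to0 .
\end{equation}
A regular $y$ will be called \emph{flat} if $W_m(0)=0$ for all $m>\beta$. If $y$ is not flat, then \eqref{goal} holds. If $y$ is flat, all $W_m$ vanish on the component of $\R^d-\Sigma^y$ containing $0$.

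\section{Mixing for all non-resonant frequencies}\label{sec:all}

Throughout this section all zeros have order $a$ and $\widehat\vf_j>0$ for every $j$. Since $\vf_j$ and $\widehat\vf_j$ are both real, they are even.

\subsection{Geometry of the limit}

We say that $\Gamma$ is \emph{layered}, with unit normal $\xi\in\R^d$, if $H$ contains a lattice of the subspace $\xi^\perp\times\{0\}$. The measures $\nu_j^y$ and the set $\Sigma^y$ are then invariant under this lattice. For instance, the limit group at the scale $r_*$ in Lemma \ref{scales} is layered, with normal $\xi_*$.

\begin{lemma}\label{geometry}
If $V'\neq\R^d$, then almost every $y$ is regular, and one of the following holds.
\begin{itemize}
\item[(a)] $\R^d-\Sigma^y$ is connected for every $y$.
\item[(b)] $\Gamma$ is layered with some normal $\xi$, and $\Sigma^y\cap\xi^\perp=\varnothing$ for almost every $y$.
\end{itemize}
\end{lemma}

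\begin{proof}
The set $\Sigma^y$ is a locally finite union of closed \emph{pieces}, one for each component of each $H_j(y)$ that meets $\R^d\times[0,1]$. A piece is either a translate of $V'$ or a strip of bounded width in such a translate. In particular $\Sigma^y$ is null. Translations of $\R^{d+1}$ act on $\widehat\Gamma$, preserving Haar measure and translating the cosets $H_j(y)$. By Fubini's theorem, almost every $y$ is regular.

If $V'$ has codimension at least two, (a) holds. So let $V'=\xi^\perp$. If $V\supset\xi^\perp\times\{0\}$, then $\Gamma$ is layered and the pieces are hyperplanes. Thus $\xi\cdot\Sigma^y$ is discrete, and (b) follows by Fubini's theorem.

In the remaining case $V$ has dimension $d-1$ and is not horizontal. The pieces are strips and $H/V\simeq\Z^2$. Consider the homomorphism $(w,h)\mapsto\xi\cdot w$ on $H/V$. If it is injective, a hyperplane parallel to $\xi^\perp$ contains at most $J$ strips. The closed set $\Sigma^y$ then meets only countably many of these hyperplanes and contains none, which gives (a). If it is not injective, its image is cyclic and its kernel in $H$ is cocompact in $\xi^\perp\times\R$. As $V$ is not horizontal, the horizontal part of this kernel is cocompact in $\xi^\perp\times\{0\}$. This gives (b).
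\end{proof}

\subsection{Absence of flat limits}

\begin{proposition}\label{connected}
Suppose that $V'\neq\R^d$, that $y$ is regular, and that $\Sigma^y$ is non-empty with connected complement. Then $y$ is not flat.
\end{proposition}

\begin{proof}
Subtract from $\vf_j(u-w)$ its Taylor polynomial of degree $\lfloor\beta\rfloor$ at $u=0$, integrate against $d\nu_j^y(w)$, and sum over $j$. The result is a locally integrable function $F$, analytic outside $\Sigma^y$, with $\nabla^mF=W_m$ for $m>\beta$. If $y$ is flat, then $F=0$ almost everywhere.

Choose $u_0\in\Sigma^y$ that is not on the relative boundary of any piece. Near $u_0$ we have $\nu_j^y=c_j\lambda$, where $\lambda$ is Lebesgue measure on $u_0+V'$ and the $c_j\geq0$ are not all zero. Let $\chi$ be a cutoff with small support, equal to $1$ near $u_0$. Near $u_0$, the function $F$ differs by a smooth function from $(\sum_jc_j\vf_j)*(\chi\lambda)$. Since $\sum_jc_j\widehat\vf_j>0$, convolution with $\sum_jc_j\vf_j$ is an elliptic pseudodifferential operator. By elliptic regularity $\lambda$ has a smooth density near $u_0$. This is impossible, because $V'\neq\R^d$.
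\end{proof}

\begin{proposition}\label{layered}
Let $\Gamma$ be layered with normal $\xi$. Suppose that $y$ is regular, $\Sigma^y\neq\varnothing$ and $\Sigma^y\cap\xi^\perp=\varnothing$. If $\beta$ is not an even integer, then $y$ is not flat.
\end{proposition}

\begin{proof}
Take an even integer $m>\beta$. For $\tau\neq0$, the integral of $\partial_\xi^m\vf_j$ over the hyperplane $\xi\cdot w=\tau$ is the inverse Fourier transform of $\sigma\mapsto(2\pi\ii\sigma)^m|\sigma|^{-\beta}\widehat\vf_j(\xi)$ at $\tau$. It therefore equals $c\,\widehat\vf_j(\xi)|\tau|^{\beta-m-1}$. The constant $c$ does not depend on $j$, and $c\neq0$ because $m-\beta$ is not an even integer.

Let $\mathcal D$ be a fundamental domain for the lattice of periods in $\xi^\perp$. Integrate the $\partial_\xi^m$-component of \eqref{field} over $\mathcal D$ and unfold. The result is
\[
c\sum_j\widehat\vf_j(\xi)\int_{\mathcal D+\R\xi}|\xi\cdot w|^{\beta-m-1}\,d\nu_j^y(w)\neq0 .
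\]
If $y$ were flat, $W_m$ would vanish on $\xi^\perp$.
\end{proof}

\subsection{The case of even $\beta$}

This case includes non-degenerate zeros in even dimension. Flat limits can now occur, and we turn to the derivatives of order exactly $\beta$. All scales above $r$ contribute to these derivatives, so an estimate for low frequencies is needed.

Fix a smooth radial function $b$ on $\R^d$, supported in the open unit ball and equal to $1$ near $0$. Let $M$ be a smooth even function on $\R^d-\{0\}$, homogeneous of degree $0$. For $X\geq1$ put
\[
M^X(x)=\sum_{k\neq0}M(k)\,b(k/X)\,e(k\cdot x).
\]
Let $k_0,k_1,\dots\in\Z^d$ be the best approximations of the form $k\cdot\alpha$. Thus $1=|k_0|<|k_1|<\cdots$, and the numbers $\Delta_i=\|k_i\cdot\alpha\|$ decrease strictly and satisfy
\[
\Delta_i=\min\{\|k\cdot\alpha\|:0<|k|<|k_{i+1}|\}.
\]
The following lemma is proved in Appendix \ref{app}.

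\begin{lemma}\label{low}
Let $i\geq1$ and $|k_i|\leq X<|k_{i+1}|$. Then $S_sM^X(x)\ll1/\Delta_i$. If $M(k_i)=0$, then
\[
S_sM^X(x)\ll\frac X{|k_{i+1}|\Delta_i}+\frac1{\Delta_{i-1}} .
\]
The implied constants depend only on $b$ and on the $C^{d+1}$ norm of $M$ on the unit sphere.
\end{lemma}

\begin{proposition}\label{even}
Let $\beta$ be an even integer, and let $r$ denote either of the scales in Lemma \ref{scales}. Suppose that its limit group is layered with normal $\xi$, and that $y$ is flat, with $\Sigma^y\neq\varnothing$ and $\Sigma^y\cap\xi^\perp=\varnothing$. If $\pi(x)\to y$ and $s/N\to1$, then \eqref{goal} holds with $m=\beta$.
\end{proposition}

\begin{proof}
We have $Ar^{-\beta}=N$. It suffices to find a unit vector $\xi'$ such that $N^{-1}\partial_{\xi'}^\beta S_s\vf(x)$ has a non-zero limit. Put
\[
M_j(\eta)=(2\pi\ii\,\xi'\cdot\eta)^\beta\,\widehat\vf_j(\eta),\qquad M_j'=M_j-M_j(\xi).
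\]
These functions are even and homogeneous of degree $0$. If $\xi'\cdot\xi\neq0$, the numbers $M_j(\xi)$ are non-zero and of one sign.

\emph{Averaging along the layer.} By periodicity, some slab $|\xi\cdot u|\leq\tau$ is disjoint from $\Sigma^y$. Let $u^\perp$ denote the projection of $u$ to $\xi^\perp$, and put
\[
\chi_R(u)=\chi_1(\xi\cdot u)\,R^{1-d}\chi_2(u^\perp/R),\qquad R\geq1 .
\]
Here $\chi_1,\chi_2$ are smooth even probability densities of compact support, and $\chi_1$ is supported in $(-\tau,\tau)$. Since $W_{\beta+1}=0$ on the slab, Proposition \ref{converge} gives, for fixed $R$,
\begin{equation}\label{avg}
\frac1N\partial_{\xi'}^\beta S_s\vf(x)=\frac1N\int\partial_{\xi'}^\beta S_s\vf(x+ru)\,\chi_R(u)\,du+o(1).
\end{equation}
For large $N$ the integrand has no singularities, so we may take the derivative in the sense of distributions and insert \eqref{decomp}.

The distribution $\partial_{\xi'}^\beta\psi$ is an integrable function of mean zero. In \eqref{avg} it is integrated against measures on $\T^d$ which converge weakly to Lebesgue measure. By Lemma \ref{count} these measures have uniformly bounded densities. So $\psi$ contributes $o(1)$.

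The contribution of $\Phi_j$ is
\begin{equation}\label{modes}
\sum_{k\neq0}M_j(k)\,\widehat\chi_R(rk)\,c_j(k),\qquad c_j(k)=\frac1N\sum_{0\leq i<s}e\big(k\cdot(x-z_j+i\alpha)\big).
\end{equation}
For every even Schwartz function $\chi$, Poisson summation gives
\begin{equation}\label{poisson}
\sum_{k\neq0}\widehat\chi(rk)\,c_j(k)=\int\chi\,d\nu_j^{x,s}-\frac sN\,\widehat\chi(0).
\end{equation}
With a further parameter $B$, split the multiplier in \eqref{modes} as
\begin{equation}\label{split}
M_j(k)=M_j(\xi)+M_j'(k)\big(1-b(Brk)\big)+M_j'(k)\,b(Brk).
\end{equation}
We let $N\to\infty$, then $R\to\infty$, and then $B\to\infty$.

\emph{The first two terms.} Since $\int\chi_R\,d\nu_j^{x,s}\to0$, the first term contributes $-M_j(\xi)$ in the limit, by \eqref{poisson}. For the second, apply \eqref{poisson} with
\[
\widehat\chi(\eta)=M_j'(\eta)\big(1-b(B\eta)\big)\,\widehat\chi_1(\xi\cdot\eta)\,\widehat\chi_2(R\eta^\perp).
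\]
The factor $M_j'(\eta)(1-b(B\eta))$ has bounded derivatives and vanishes on the line $\R\xi$. Hence, after the substitution $\eta^\perp\mapsto\eta^\perp/R$, the function $\widehat\chi$ tends to $0$ in Schwartz space as $R\to\infty$. It follows that
\[
|\chi(u)|\leq\eps_R\,R^{1-d}\big(1+|\xi\cdot u|+|u^\perp|/R\big)^{-d-1},\qquad\eps_R\to0 .
\]
The second term therefore contributes $O(\eps_R)$.

\emph{The third term.} Put $X=1/(Br)$ and let $|k_i|\leq X<|k_{i+1}|$. The contribution of the third term in \eqref{split} is an average of values of $N^{-1}S_s(M_j')^X$.

Suppose first that the limit group contains no vertical vector. Since it is discrete, $\liminf_NN\Delta_i\to\infty$ as $B\to\infty$. By Lemma \ref{low} the third term is negligible. Taking $\xi'=\xi$, we obtain the limit $-\sum_jM_j(\xi)\neq0$.

Otherwise $r$ is the smaller scale in case (II). There is $B_0$ such that $0$ and $\pm g_*$ are the only elements $(\eta,\theta)\in\Gamma$ with $|\eta|\leq1/B_0$ and $|\theta|\leq|\theta_*|$. For $B\geq B_0$ and large $N$ we thus have
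\[
k_i=\pm k_*,\qquad |k_{i+1}|>1/(B_0r),\qquad N\Delta_i\to|\theta_*| .
\]
Moreover $N\Delta_{i-1}\to\infty$, by the description of the limit group at the scale $r_*$. By Lemma \ref{low}, replacing $M_j'$ by the constant $M_j'(k_*)$ changes the third term by $O(1/B)+o(1)$. This constant tends to $M_j(\xi_*)-M_j(\xi)$.

The projection of $\Gamma$ to $\R^d$ is now discrete, so $\nu_j^y$ is periodic under a lattice of $\R^d$. Let $\varrho_j\geq0$ be its mean density; the $\varrho_j$ are not all zero. For large $B$, the function $b(B\,\cdot)$ vanishes at every non-zero frequency of $\nu_j^y$. By \eqref{poisson},
\[
\sum_{k\neq0}b(Brk)\,\widehat\chi_R(rk)\,c_j(k)\to\varrho_j-1 .
\]
Altogether,
\[
\frac1N\partial_{\xi'}^\beta S_s\vf(x)\to\sum_j\Big(-M_j(\xi)+\big(M_j(\xi_*)-M_j(\xi)\big)(\varrho_j-1)\Big).
\]
If $\xi_*=\pm\xi$, take $\xi'=\xi$; the limit is $-\sum_jM_j(\xi)\neq0$. If not, take $\xi'\perp\xi_*$ with $\xi'\cdot\xi\neq0$. Then $M_j(\xi_*)=0$, and the limit is $-\sum_j\varrho_jM_j(\xi)\neq0$.
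\end{proof}

\subsection{Proof of Theorem \ref{thmA}}

Given a sequence $N\to\infty$, choose a subsequence and a scale $r$ as in Lemma \ref{scales}. Let $U_m$ be the set of $y\in\widehat\Gamma$ with the following property: whenever $\pi(x)\to y$ along a subsequence, $\Theta_K(x,N)\to0$ along it for all $K\geq m$. These sets increase with $m$. We claim that their union contains almost every $y$.

Consider first the $y$ with $\Sigma^y\neq\varnothing$. By Lemma \ref{geometry} and Propositions \ref{connected}, \ref{layered} and \ref{even}, almost every such $y$ satisfies \eqref{goal}, with an $m$ that depends only on $y$. Applying \eqref{gain} to the $s\in I_N$ that realises the maximum in $\Theta_K$, we get $y\in U_m$.

In case (I), the projection of $H$ to the last coordinate is dense in $\R$, so $\Sigma^y$ is never empty. In case (II), the projection of $\Gamma$ to $\R^d$ is discrete with kernel $\Z g_*$. Hence $\Sigma^y\neq\varnothing$ if and only if
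\[
y(g_*)\,e(\theta_*h)=\zeta_j(g_*)\qquad\text{for some $j$ and some }h\in[0,1].
\]
Now $y(g_*)$ determines a character $y_*$ of the limit group at the scale $r_*$, and the displayed condition says exactly that $0\in\Sigma^{y_*}$. The set $\Sigma^{y_*}$ is non-empty and invariant under $\xi_*^\perp$. So if $\Sigma^y=\varnothing$, then $y_*$ is regular and $\Sigma^{y_*}\cap\xi_*^\perp=\varnothing$. Propositions \ref{layered} and \ref{even} then give \eqref{goal} at the scale $r_*$. This proves the claim.

Given $\eps>0$, choose $K$ such that $U_K$ has outer measure at least $1-\eps$. For $\eta>0$, let $\mathcal F$ be the set of subsequential limits of $\pi(x)$, taken over points with $\Theta_K(x,N)>\eta$. It is closed and disjoint from $U_K$, so its measure is at most $\eps$. Every neighbourhood of $\mathcal F$ eventually contains $\pi(\{\Theta_K>\eta\})$. Since $\pi$ equidistributes, $\limsup\Leb\{\Theta_K>\eta\}\leq\eps$. Proposition \ref{criterion} completes the proof. \qed

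\section{Degenerate rest points}\label{sec:deg}

\subsection{Diophantine conditions}

We now make no assumption on the $\widehat\vf_j$, and some of the $\vf_j$ may vanish.

\begin{lemma}\label{dio}
Almost every $\alpha$ has the following properties.
\begin{itemize}
\item[(i)] There are $N'=N'(N)$, with $N'=o(N)$ and $N'=N^{1-o(1)}$, such that the lattices $L_{N'}(N'^{-1/d})$ stay in a compact set of unimodular lattices.
\item[(ii)] For all $j,j'$ we have $\dist(z_j-z_{j'}+i\alpha,\Z^d)\geq|i|^{-1/d-o(1)}$ as $|i|\to\infty$.
\item[(iii)] In \eqref{window} one can take $E_N\leq N^{1-c}$ for some $c>0$.
\end{itemize}
\end{lemma}

\begin{proof}
For $N'=\exp(dt)$, the lattice in (i) is $\Z^nu_\alpha a_t$, where
\[
u_\alpha=\begin{pmatrix}1_d&\alpha\\0&1\end{pmatrix},\qquad a_t=\diag(e^{-t},\dots,e^{-t},e^{dt}).
\]
The flow $a_t$ on $\SL(n,\Z)\backslash\SL(n,\R)$ is ergodic \cite{Mo}. Hence almost every orbit visits a fixed compact set with positive limiting frequency. Almost every matrix factors as $u_\alpha v$ with $v$ block lower triangular, and $a_{-t}va_t$ is bounded for $t\geq0$; see \cite[Sections 2.2 and 2.5]{KLM}. By Fubini's theorem, for almost every $\alpha$ the orbit of $u_\alpha$ lies in a compact set for a set of times that has a positive density. Such a set meets an interval $[t-o(t),t]$ for every large $t$. Taking $\exp(dt)=N/\log N$ gives (i).

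Since $z_j-z_{j'}+i\alpha=o_j'-o_{j'}'+(i-h_j+h_{j'})\alpha$, property (ii) follows from the Borel--Cantelli lemma. For (iii), note that $\vf$ has a H\"older modulus of continuity in $L^1$. It is therefore within $O(X^{-c})$ in $L^1$ of its Fej\'er mean of degree $X$. For Diophantine $\alpha$ this gives $\int|S_s\vf-s|\ll sX^{-c}+X^C$, and we take for $X$ a small power of $N$.
\end{proof}

\subsection{A lower bound for Birkhoff sums}

We use propagation of smallness for analytic functions \cite{Ve,AE} in the following form. Let $G$ be holomorphic and bounded by $1$ in a fixed complex neighbourhood of a closed real ball. If $|G|\leq\eps$ on a subset of the ball of measure at least $c_0$, then $|G|\leq C\eps^c$ on the whole ball. The constants $C,c>0$ depend only on the ball, the neighbourhood and $c_0$.

\begin{proposition}\label{small}
Let $\alpha$ be as in Lemma \ref{dio}, let $m>\beta$ be an integer, and put $\lambda=(\gamma+m)/d$. Then for every $\sigma>0$,
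\[
\Leb\{x:|\nabla^mS_N\vf(x)|\leq N^{\lambda-\sigma}\}\to0\qquad(N\to\infty).
\]
\end{proposition}

\begin{proof}
Suppose that this set, which we call $\mathcal B$, has measure at least $\eps$ along a sequence. Below, $c>0$ denotes constants that may change from line to line. Put $r=N'^{-1/d}$. By (i), the lattices $L_{N'}(r)^*$ are uniformly discrete and meet every ball of some fixed radius $C_0$.

Let $q_0=\lceil3C_0N'\rceil$. Two of the sets $\mathcal B-iq_0\alpha$, $0\leq i\leq2/\eps$, intersect in measure at least $c$. So there is $q$ with $q_0\leq q\ll N'$ and $\Leb(\mathcal B\cap(\mathcal B-q\alpha))\geq c$. By the cocycle identity,
\[
S_N\vf(x+q\alpha)-S_N\vf(x)=S_q\vf(x+N\alpha)-S_q\vf(x).
\]
By Fubini's theorem there is therefore a point $x$ such that
\begin{equation}\label{diff}
\big|\nabla^mS_q\vf(x+N\alpha+ru)-\nabla^mS_q\vf(x+ru)\big|\leq2N^{\lambda-\sigma}
\end{equation}
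for all $u$ in a subset of the unit ball of measure at least $c$.

Call $w=(z_j+p-x-i\alpha)/r$ a \emph{positive atom} of type $j$ if $N\leq i<N+q$, and a \emph{negative atom} of type $j$ if $0\leq i<q$. Every unit ball contains boundedly many atoms, and every ball of radius $C_0$ contains atoms of all types. By (ii), atoms of opposite sign are at distance at least $N^{-o(1)}$. Along a subsequence the atoms converge to a locally finite set $\mathcal X$. Put
\[
G(u)=\sum_w\pm\nabla^m\vf_{j(w)}(u-w),
\]
where the sum is over all atoms, with their signs and types. These functions are holomorphic and uniformly bounded in a complex neighbourhood of each compact subset of $\R^d-\mathcal X$.

Multiply \eqref{diff} by $r^{\gamma+m}=N^{-\lambda+o(1)}$ and argue as in \eqref{approx}. We get $G\ll N^{-c}$ on a set of measure at least $c$ that stays away from $\mathcal X$. Since $\R^d-\mathcal X$ is connected, propagation of smallness along chains of balls gives
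\begin{equation}\label{Gsmall}
G\ll N^{-c}\quad\text{on each compact subset of }\R^d-\mathcal X,
\end{equation}
with $c$ depending on the subset.

Let $w_0\in\mathcal X$ be a limit of atoms with $\vf_j\neq0$. Let $w_0+v_1,\dots,w_0+v_I$ be all atoms with $\vf_j\neq0$ that converge to $w_0$. We may assume that their number, signs and types $j_1,\dots,j_I$ are constant. The remaining atoms contribute to $G(w_0+u)$ a function $G_0(u)$ that is holomorphic and bounded in a fixed complex ball $|u|<3\eps_0$, where $\eps_0$ is small. For a real unit vector $\vartheta$ and $\eps_0/2<\zeta<2\eps_0$, homogeneity and Taylor expansion give
\begin{equation}\label{laurent}
G(w_0+\zeta\vartheta)=\sum_{l\geq0}A_l(\vartheta)\,\zeta^{-\gamma-m-l}+G_0(\zeta\vartheta),
\end{equation}
where
\[
A_l=\frac1{l!}\sum_{i=1}^I\pm(-v_i\cdot\nabla)^l\nabla^m\vf_{j_i}.
\]
The right side of \eqref{laurent} is holomorphic and bounded on the universal cover of the annulus $\eps_0/2<|\zeta|<2\eps_0$. By \eqref{Gsmall} and the two-constants theorem it is $O(N^{-c})$ for $|\zeta|=\eps_0$ and $|\arg\zeta|\leq4\pi$. If $\gamma$ is an integer, Cauchy's formula gives
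\begin{equation}\label{Asmall}
\sup_{|\vartheta|=1}|A_l(\vartheta)|\ll N^{-c}\qquad\text{for each }l .
\end{equation}
If $\gamma$ is not an integer, take the difference between two consecutive sheets. This removes $G_0$ and multiplies the series by $e(-\gamma)-1\neq0$. After multiplication by $\zeta^\gamma$, Cauchy's formula gives \eqref{Asmall} again.

The integrals $a_l(v)=\int_{|\vartheta|=1}|A_l|^2$ are polynomials in $v=(v_1,\dots,v_I)$. By Hilbert's basis theorem there is $l_0$ such that all of them vanish wherever $a_0+\dots+a_{l_0}$ does. At such a $v$, the function $\sum_i\pm\nabla^m\vf_{j_i}(u-v_i)$ vanishes for large $|u|$, and hence everywhere outside the points $v_i$. Two atoms of opposite sign must then coincide. Indeed, the terms with $v_i=v_1$ would otherwise add up to $\pm\nabla^m$ of a positive function homogeneous of degree $-\gamma$, which is unbounded near $v_1$.

Let $\Pi(v)$ be the product of $|v_i-v_{i'}|^2$ over the pairs of opposite sign, the empty product being $1$. We have shown that $\Pi$ vanishes on the zero set of $a_0+\dots+a_{l_0}$. By the \L ojasiewicz inequality \cite[Corollary 2.6.7]{BCR}, there is $C$ such that $a_0+\dots+a_{l_0}\gg\Pi^C$ for $|v|\leq1$. But $\Pi(v)\geq N^{-o(1)}$ for our atoms, which contradicts \eqref{Asmall}.
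\end{proof}

\subsection{Proof of Theorem \ref{thmB}}

For $m>\beta$ and $\lambda=(\gamma+m)/d>1$ we have
\begin{equation}\label{weak}
\Leb\{x:D_m(x,s)>Rs^\lambda\}\ll R^{-1/\lambda}\qquad(R\geq1).
\end{equation}
To see this, discard the $x$ for which $\delta(x+i\alpha)^d<R^{-1/\lambda}/s$ for some $i<s$, and apply Markov's inequality on the rest.

Fix $m$, take $c$ as in Lemma \ref{dio}(iii), and let $0<\sigma<\min\{c\lambda,\gamma/(2d)\}$. By \eqref{weak}, outside a set of measure $o(1)$,
\[
\max_{s\in I_N}|\nabla^mS_s\vf-\nabla^mS_N\vf|\ll E_N^\lambda\log N=o(N^{\lambda-\sigma}).
\]
Put $K=2m$. Proposition \ref{small} and \eqref{weak} show that, outside a set of measure $o(1)$ and for all $s\in I_N$,
\[
\Lambda_K\gg N^{\frac1d+\frac\gamma{2md}},\qquad D_{K+1}^{1/(K+1)}\leq N^{\frac1d+\frac\gamma{(2m+1)d}+o(1)} .
\]
Thus $\Theta_K\to0$ in measure, and Proposition \ref{criterion} applies. \qed

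\subsection{Proof of Theorem \ref{thmC}}

Write $w=(w',w'')\in\R^2\times\R^5$ and put
\[
P(w)=|w'|^4-|w'|^2|w''|^2+|w''|^4,\qquad\rho_1=1/P .
\]
The form $P$ is positive definite. Let $\Phi(x)=\sum_{k\neq0}\widehat\rho_1(k)e(k\cdot x)$ on $\T^7$. As in \eqref{period}, $\nabla^4\Phi=\sum_p\nabla^4\rho_1(\cdot+p)$. Hence $\Phi$ is analytic away from $0$, and $\Phi-\rho_1$ is analytic near $0$. Choose $C$ so large that $\rho=\Phi+C>0$. Near $0$ we have $f=1/\rho=P/(1+P(\rho-\rho_1))$. So $f$ is analytic on $\T^7$, and its only zero has order $4$ and profile $\rho_1$. By Theorem \ref{thmB}, the flow is mixing for almost every $\omega$.

We claim that $\bar\rho(x')=\int_{\T^5}\rho(x',x'')\,dx''$ equals $C$ for $x'\neq0$. Near $x'=0$, up to a smooth term and a constant factor, $\bar\rho$ is
\[
\int_0^{1/4}\frac{s^4\,ds}{t^4-t^2s^2+s^4}=\frac14+\int_0^{1/4}\frac{t^2s^2-t^4}{t^4-t^2s^2+s^4}\,ds,\qquad t=|x'| .
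\]
The integral of the last integrand over $(0,\infty)$ is
\[
t\int_0^\infty\frac{s^2-1}{1-s^2+s^4}\,ds=0,
\]
by the substitution $s\mapsto1/s$. Its integral over $(1/4,\infty)$ is a smooth function of $t^2$. Hence $\bar\rho$ extends smoothly to $\T^2$, and its Fourier coefficients $\widehat\rho_1(k',0)$, $k'\neq0$, decay rapidly. They are also homogeneous in $k'$, so they vanish. This proves the claim.

Let $k=(k',0)\in\Z^7$ be primitive, and let $\omega\in k^\perp$ be Diophantine with respect to the lattice $\Z^7\cap k^\perp$. As $k$ varies, such vectors $\omega$ are dense in $\R^7$. The six-dimensional tori $k\cdot x=c\pmod1$ are invariant. For $c\neq0$ the function $\rho$ is smooth on such a torus, and by the claim its mean there is $C$. We can therefore solve $\omega\cdot\nabla h=\rho/C-1$ on this torus with $h$ smooth. The map $x\mapsto x+h(x)\omega$ is homotopic to the identity and has Jacobian $\rho/C>0$, so it is a diffeomorphism. It conjugates \eqref{ode} to the linear flow of $\omega/C$, which does not depend on $c$. Consequently $T^tx\to x$ almost everywhere along any sequence $t\to\infty$ with $t\omega/C\to0$ in $\T^7$.

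For each integer $l\geq1$, consider the set of $\omega$ for which
\[
\int\dist(T^tx,x)\,d\mu(x)<1/l\qquad\text{for some }t>l .
\]
It is open, because the flow depends continuously on $\omega$, and we have just shown that it is dense. The flow is rigid for every $\omega$ in the intersection of these sets. \qed

\appendix

\section{Low frequency modes}\label{app}

We prove Lemma \ref{low}, beginning with a single block of frequencies.

\begin{lemma}\label{block}
Let $\sigma$ be smooth and supported in the open unit ball, let $X\geq1$ and $N\geq2$, and put $G(x)=\sum_{k\neq0}\sigma(k/X)e(k\cdot x)$. Suppose that $\|k\cdot\alpha\|\geq1/N$ whenever $k\neq0$ and $\sigma(k/X)\neq0$. Let $n_0\geq1$ be the number of $k\in\Z^d$ with $|k|<X$ and $\|k\cdot\alpha\|<1/N$. Then $S_sG(x)\ll n_0N$ for all $x$ and $s$, with a constant depending only on the $C^{d+1}$ norm of $\sigma$.
\end{lemma}

\begin{proof}
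By Poisson summation, $G(x)\ll1+X^d\sum_p(1+X|x+p|)^{-d-1}$. Lemma \ref{count} with $r=1/X$ shows that the sum of $|G|$ over any $\lceil N\rceil$ consecutive points of an orbit is $O(n_0N)$. Hence
\[
S_sG(x)-S_sG(x+i\alpha)\ll n_0(N+|i|)\qquad(i\in\Z).
\]
Let $w$ be a Schwartz function on $\R$ with $\widehat w(0)=1$ and $\widehat w$ supported in $(-1,1)$. The weights $N^{-1}w(i/N)$ have sum $1$, and by hypothesis $\sum_iw(i/N)G(x+i\alpha)=0$. Averaging the last display with these weights proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{low}]
We first show that
\begin{equation}\label{gap}
\|k\cdot\alpha\|\geq\frac{\Delta_i|k_{i+1}|}{2|k_i|}\qquad\text{if }|k|<\tfrac12|k_{i+1}|\text{ and }k\notin\Z k_i .
\end{equation}
There is an integer $l$ with $|l|\leq\|k\cdot\alpha\|/\Delta_i$ and $\|(k-lk_i)\cdot\alpha\|<\Delta_i$. Since $k-lk_i\neq0$, its length is at least $|k_{i+1}|$. So $|l||k_i|\geq|k_{i+1}|/2$, which gives \eqref{gap}.

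Suppose that $M(k_i)=0$, so that $M$ vanishes on $\R k_i-\{0\}$. Let $|k_i|\leq X\leq|k_{i+1}|$ and $\max\{X/2,|k_i|\}\leq X'\leq X$. We apply Lemma \ref{block} to $G=M^X-M^{X'}$, whose symbol has bounded $C^{d+1}$ norm. If $X\leq|k_{i+1}|/2$, take $N=2|k_i|/(\Delta_i|k_{i+1}|)$. By \eqref{gap} we have $n_0\leq3X/|k_i|$, and $N\geq2$ unless $G=0$. If $X>|k_{i+1}|/2$, take $N=1/\Delta_i$, so that $n_0=1$. In both cases $S_sG\ll X/(|k_{i+1}|\Delta_i)$. Dyadic summation gives
\begin{equation}\label{oneblock}
S_s\big(M^X-M^{|k_i|}\big)\ll\frac X{|k_{i+1}|\Delta_i}\qquad\text{if }M(k_i)=0 .
\end{equation}

For constant $M$, Lemma \ref{block} applies directly to $M^X$, with $N=1/\Delta_i$ and $n_0=1$. Writing a general $M$ as $M(k_i)+(M-M(k_i))$, we obtain
\begin{equation}\label{anyblock}
S_s\big(M^X-M^{|k_i|}\big)\ll1/\Delta_i\qquad(|k_i|\leq X\leq|k_{i+1}|).
\end{equation}

It remains to sum over the blocks, using the standard fact that $\sum_{l\leq i}1/\Delta_l\ll1/\Delta_i$. To prove it, choose the signs of the $k_l$ so that $k_l\cdot\alpha\equiv\Delta_l\pmod1$. Let $l<l'$ and $\Delta_{l'}>\Delta_l/2$. Then $\|(k_{l'}-k_l)\cdot\alpha\|<\Delta_{l'}$, so $|k_{l'}-k_l|>|k_{l'}|$, and the angle between $k_l$ and $k_{l'}$ exceeds $\pi/3$. Hence each dyadic interval contains boundedly many $\Delta_l$, and the fact follows.

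Since $M^1=0$, summing \eqref{anyblock} over the blocks gives the first estimate of the lemma. Using \eqref{oneblock} for the last block gives the second.
\end{proof}

\end{document}
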